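\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[$C^*$-structures and genus two]{$C^*$-structures on fusion categories and Frobenius-Schur indicators of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\TV}{TV}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
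\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\val}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We show that a spherical fusion category admits a $C^*$-structure if and only if its Turaev-Viro invariants obey the well-known upper bound in terms of the Heegaard genus. For a pseudo-unitary category, it suffices that these invariants be bounded on manifolds of genus two. In particular, a semisimple complex Hopf algebra is a Hopf $C^*$-algebra exactly when the genus two analogues of its Frobenius-Schur indicators are bounded. For modular categories, we obtain a similar criterion involving only two-bridge links. The proofs combine the Hodge structures on conformal blocks with real invariant theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Frobenius-Schur indicators and the Heegaard genus}

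The base field is $\mathbb{C}$, and all $3$-manifolds are closed, connected and oriented. For a finite group $G$, the $n$-th Frobenius-Schur indicator of the regular representation counts the solutions of $g^n=1$. It is thus the value at the lens space $L(n,1)$ of the invariant
\[
 K_G(M)=\#\Hom(\pi_1(M),G).
\]
If $M$ has Heegaard genus $g(M)$, then $\pi_1(M)$ has $g(M)$ generators, so that $K_G(M)\le |G|^{g(M)}$.

Kuperberg \cite{Kup} extended $K_G$ to an invariant $K_H$ attached to a semisimple Hopf algebra $H$. More generally, a spherical fusion category $\cC$ has the Turaev-Viro invariant $\TV_\cC$, and $K_H=\dim(H)\TV_{\Rep(H)}$ \cite{BW}. The values at the spaces $L(n,1)$ are again given by the indicators (cf.\ \cite{NS}). We may therefore regard the values at manifolds of Heegaard genus $g$ as {\em indicators of genus $g$}.

Suppose that $\cC$ is {\em unitarizable}, that is, tensor equivalent to a $C^*$-tensor category. Then the bound for groups survives in the form
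\begin{equation}\label{eq:genus-bound}
 |\TV_\cC(M)|\le \dim(\cC)^{g(M)-1}.
\end{equation}
This is the Cauchy-Schwarz inequality in the associated unitary topological field theory; see \cite[\S IV.11]{Tur} and \cite{Gar}. The aim of this paper is to prove the converse.

\subsection{Existence of $C^*$-structures}

Shimizu \cite[Problem 1.1]{Shi} asked when real, complex and quaternionic representations of a Hopf algebra can be defined and detected by the indicator. He answered this for Hopf $C^*$-algebras, as a consequence of a Frobenius-Schur theorem for $C^*$-categories. Positivity is essential in his proof. To know the scope of his answer, one has to solve the following problem.

\begin{problem}\label{prob:1}
Which fusion categories are unitarizable? Which semisimple Hopf algebras are Hopf $C^*$-algebras?
\end{problem}

A unitarizable fusion category is {\em pseudo-unitary}: $\dim(\cC)=\FPdim(\cC)$. The category $\Rep(H)$ always has this property \cite{ENO}. Whether it is sufficient is an open question, for categories \cite[\S1.3]{JR} as well as for Hopf algebras \cite{And}. Galindo, Hong and Rowell \cite{GHR} proved that weakly group-theoretical categories are unitarizable. Reutter \cite{Reu} proved that a $C^*$-structure is unique when it exists. By \cite{CGGH,GYZ}, its existence is invariant under Morita equivalence.

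In the braided case, a $C^*$-structure makes all the braid group representations unitary \cite{Gal}. This suggests a second problem.

\begin{problem}\label{prob:2}
Can the unitarizability of a braided fusion category be read off from its braid group representations? If so, how many strands are needed?
\end{problem}

The closest results known to us are due to Li and Ruan \cite{LR} and to Asher, Berean-Dutcher, Cordova, Parra-Martinez and Tuddenham \cite{ABCPT}. They show that a modular category is pseudo-unitary, and even weakly integral, if its braid group images are finite for every number of strands. These results do not produce a $C^*$-structure.

\subsection{Summary of results}

Our answer to Problem~\ref{prob:1} is the following criterion, proved in \S\ref{subsec:spherical}.

\begin{theorem}\label{thm:main}
For a spherical fusion category $\cC$, the following are equivalent:
\begin{enumerate}
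\item $\cC$ is unitarizable.
\item The inequality \eqref{eq:genus-bound} holds for every $3$-manifold $M$.
\item $\cC$ is pseudo-unitary, and $\TV_\cC$ is bounded on the set of $3$-manifolds of Heegaard genus at most two.
\end{enumerate}
\end{theorem}

In particular, a semisimple Hopf algebra is a Hopf $C^*$-algebra if and only if its indicators of genus at most two are bounded (Corollary~\ref{cor:Hopf}). Boundedness in genus one holds for every spherical fusion category, by the congruence subgroup theorem \cite{NS}. So genus two is the first genus in which boundedness is not already known to be automatic.

For Problem~\ref{prob:2}, we prove that a modular category is unitarizable if and only if
\begin{equation}\label{eq:link-bound}
 |J_a(L)|\le \dim(a)^2
\end{equation}
for all simple objects $a$ and all two-bridge links $L$ with two components (Theorem~\ref{thm:modular}). Here $J_a(L)$ is the invariant of $L$ with both components colored by $a$. We also prove that a pseudo-unitary braided fusion category is unitarizable as soon as its pure braid group representations on three strands are bounded (Theorem~\ref{thm:braided}). No restriction on the fusion rules is made.

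After fixing notation in \S\ref{sec:tangles}, we proceed in two steps. In \S\ref{sec:Hodge}, we use Godfard's Hodge structures on conformal blocks \cite{God1,God2}, which give a grading operator $Y_{ab}^c$ on each space $\Hom(c,a\otimes b)$. We normalize these operators so that they are preserved by the duality functor. Then the number
\[
 \sum_c \dim(c)\tr\bigl((Y_{ab}^c)^2\bigr)
\]
is expressed through the invariants of two-bridge links, and it vanishes when these are bounded. If the dimensions are positive, this forces $Y=0$, and hence all the braid group representations are unitarizable. In \S\ref{sec:C-star}, we pass from unitarizable braid group representations to a $C^*$-structure on the category. The criteria are assembled in \S\ref{sec:criteria}, which ends with two examples.

We do not decide whether every pseudo-unitary fusion category is unitarizable. Our results reduce that question to an estimate in genus two. They also show that, for a counterexample, the invariants would grow exponentially along a sequence of surgeries on two-bridge links (Remark~\ref{rem:growth}).

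\section{Tangles and their invariants}\label{sec:tangles}

\subsection{Conventions}

We refer to \cite{EGNO} for fusion categories and to \cite{Tur} for the graphical calculus. Let $\cB$ be a ribbon fusion category, that is, a braided fusion category with a spherical structure. We fix a set $\Irr(\cB)$ of representatives of the simple objects. The dimensions $d_a=\dim(a)$ of simple objects are non-zero real numbers, and their twists $\theta_a$ are roots of unity. For a word $w=(a_1,\dots,a_n)$ of simple objects and a simple object $c$, we put
\[
 X_w=a_1\otimes\dots\otimes a_n,\qquad V(c;w)=\Hom(c,X_w),\qquad V_{ab}^c=V(c;a,b).
\]
The categorical trace is related to the ordinary one by
\begin{equation}\label{eq:trace}
 \Tr(f)=\sum_{c\in\Irr(\cB)} d_c\tr\bigl(f\,|\,V(c;w)\bigr)\qquad(f\in\End(X_w)).
\end{equation}
The pure braid group $P_n$ acts on $V(c;w)$. A finite-dimensional representation of a group is {\em bounded} if its image is bounded. This is equivalent to the existence of an invariant inner product.

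A pseudo-unitary fusion category has a unique spherical structure with all $d_a>0$ \cite[Proposition 8.23]{ENO}, which we call the {\em positive} one. The next lemma is standard.

\begin{lemma}\label{lem:o}
Let $\cB$ be modular, with unnormalized $S$-matrix $(S_{ab})$. There is a simple object $o$ such that $S_{oa}=d_o\FPdim(a)$ for all $a$. If $|d_o|\ge1$, then $\cB$ is pseudo-unitary.
\end{lemma}
\begin{proof}
Every character of the Grothendieck ring has the form $a\mapsto S_{oa}/d_o$. For the character $\FPdim$, the orthogonality relation gives $d_o^2\FPdim(\cB)=\dim(\cB)$. One always has $\dim(\cB)\le\FPdim(\cB)$.
\end{proof}

\subsection{Tangles}

Let $\cT$ be the category whose objects are words in the letters $(a,+)$ and $(a,-)$ with $a\in\Irr(\cB)$, and whose morphisms are linear combinations of isotopy classes of colored framed oriented tangles. We write $\xi\mapsto\val{\xi}$ for the evaluation functor $\cT\to\cB$, which sends these letters to $a$ and $a^*$. For a tangle $\xi$, let $\xi^\dagger$ be its reflection in a horizontal plane, with all orientations reversed. We extend $\dagger$ anti-linearly. For a framed braid $\beta$, we have $\beta^\dagger=\beta^{-1}$. Note that $\dagger$ is an operation on $\cT$ and is not assumed to descend to $\cB$.

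\begin{lemma}\label{lem:sign}
A change of the spherical structure of $\cB$ multiplies each $d_a$ by a sign $\chi(a)$. It multiplies the value of a link with colors $a_i$ and framings $f_i$ by $\prod_i\chi(a_i)^{f_i+1}$.
\end{lemma}
\begin{proof}
Two spherical structures differ by a tensor automorphism $\chi$ of the identity functor with $\chi^2=1$. In a link diagram, the $i$-th component acquires the factor $\chi(a_i)^{r_i}$, where $r_i$ is its rotation number. The sum of the rotation number and the writhe of a knot diagram is odd.
\end{proof}

For simple objects $a$ and $b$, let
\[
 v_{ab}\in V(\one;a,b,b^*,a^*)
\]
be the coevaluation of $a\otimes b$, drawn as two nested cups. Let $\varphi_{ab}$ be the linear form on the same space given by two nested caps. The isomorphism
\begin{equation}\label{eq:End}
 \End(a\otimes b)\to V(\one;a,b,b^*,a^*),\qquad f\mapsto(f\otimes\id)v_{ab}
\end{equation}
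identifies $v_{ab}$ with the identity and $\varphi_{ab}$ with $\Tr$. For $\beta\in P_4$, we define
\[
 J_{ab}(\beta)=\varphi_{ab}(\beta v_{ab}).
\]
This is the invariant of a framed two-bridge link $L_\beta$, whose two components are colored by $a$ and $b$. We count the trivial link with two components among the two-bridge links.

\subsection{Turaev-Viro invariants}

Let $\cC$ be a spherical fusion category, and put $D=\dim(\cC)$. The center $\cZ(\cC)$ is modular, with $\dim\cZ(\cC)=D^2$ and $\FPdim\cZ(\cC)=\FPdim(\cC)^2$. By \cite{TV}, $\TV_\cC$ is the Reshetikhin-Turaev invariant of $\cZ(\cC)$. Thus, if $M$ is obtained by surgery on a framed link $L$ with $n$ components, then
\begin{equation}\label{eq:surgery}
 \TV_\cC(M)=D^{-n-1}\sum_{a_1,\dots,a_n\in\Irr(\cZ(\cC))}d_{a_1}\cdots d_{a_n}\val{L(a_1,\dots,a_n)}.
\end{equation}
Every $3$-manifold has such a presentation with all framings even \cite{Kap}. By Lemma~\ref{lem:sign}, $\TV_\cC$ is therefore independent of the spherical structure of $\cC$.

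Let $M_\beta$ be the result of surgery on $L_\beta$. The exterior of a two-bridge link has a Heegaard splitting of genus two. Hence
\begin{equation}\label{eq:M-beta}
 g(M_\beta)\le2,\qquad \TV_\cC(M_\beta)=D^{-3}\sum_{a,b\in\Irr(\cZ(\cC))}d_ad_b\,J_{ab}(\beta).
\end{equation}

\section{Hodge gradings}\label{sec:Hodge}

\subsection{Hodge structures on conformal blocks}

By a {\em variation} on a local system $V$, we mean a polarizable complex variation of Hodge structure. We record only the first Hodge index, and we allow it to be real. Thus a variation is a smooth decomposition $V=\bigoplus_pE^p$ such that the flat connection satisfies
\begin{equation}\label{eq:Griffiths}
 \nabla E^p\subset A^{1,0}(E^{p-1})\oplus A^1(E^p)\oplus A^{0,1}(E^{p+1}).
\end{equation}
Moreover, there must be a flat Hermitian form, called a polarization, for which the $E^p$ are mutually orthogonal and definite, with opposite signs on $E^p$ and $E^{p+1}$. The {\em grading operator} $Y(z)$ at a point $z$ acts by $p$ on the fiber of $E^p$. Its spectrum does not depend on $z$.

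Suppose that the base is a connected smooth proper Deligne-Mumford stack. We use the following consequence of the theorem of the fixed part; see \cite[1.13]{Del}, \cite[\S4]{Sim} and, for the setting of stacks, \cite{God1}. A local system carrying a variation is semisimple, say $V=\bigoplus_iW_i\otimes N_i$ with pairwise non-isomorphic irreducible $W_i$. Each $W_i$ carries a variation, whose grading operator $Y_i(z)$ is unique up to an additive constant, and
\begin{equation}\label{eq:Deligne}
 Y(z)=\bigoplus_i\bigl(Y_i(z)\otimes\id+\id\otimes A_i\bigr)
\end{equation}
with constant operators $A_i\in\End(N_i)$. By the uniqueness, $W_i$ is bounded if and only if $Y_i$ is a scalar. We draw three consequences.

\begin{lemma}\label{lem:VHS}
Let $V$ be as above.
\begin{enumerate}
\item The grading operators of two variations on $V$ differ by a flat endomorphism.
\item Identify the fibers at $z$ and $z'$ along a path. Then $Y(z')-Y(z)$ lies in
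\[
 \mathfrak{N}(V):=\bigoplus_{W_i\ \mathrm{unbounded}}\End(W_i)\otimes\id.
\]
\item If $Y(z)=0$ for some $z$, then $V$ is bounded. \qed
\end{enumerate}
\end{lemma}

Now let $\cB$ be a ribbon fusion category. The representation $V(c;w)$ of $P_n$ is a local system on the space of configurations of $n$ points in $\mathbb{C}$. It comes from a local system on a smooth proper Deligne-Mumford stack $\Mbar_n$, whose coarse space is the moduli space of stable rational curves with $n+1$ marked points. Each bracketing $T$ of $n$ letters defines a point $z_T\in\Mbar_n$ in the closure of the real chamber $z_1<\dots<z_n$. Parallel transport in this chamber identifies all the fibers at the points $z_T$ with $\Hom(c,X_w)$. The bracketing $T$ decomposes this space into a direct sum of tensor products of spaces $V_{xy}^e$.

Godfard \cite{God1,God2} proved that these local systems carry variations which are compatible with gluing, with forgetting a point colored by $\one$, and with permutations of the points. We need the following part of his theorem.

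\begin{theorem}[Godfard]\label{thm:Godfard}
There are variations on all the local systems $V(c;w)$ with the following properties, where $Y_{ab}^c$ denotes the grading operator on $V_{ab}^c$:
\begin{enumerate}
\item The variations are equivariant under permutations of the points. In particular, the spectrum of $Y$ on $V(c;w)$ does not depend on the order of the letters of $w$.
\item On each tensor product in the decomposition given by $T$, the operator $Y(z_T)$ is the sum of the operators $Y_{xy}^e$ acting on the factors.
\item $Y_{a\one}^a=Y_{\one a}^a=0$.
\end{enumerate}
\end{theorem}

We write $Y_{ab}\in\End(a\otimes b)$ for the morphism acting by $Y_{ab}^c$ on each $V_{ab}^c$. For a function $\varepsilon:\Irr(\cB)\to\mathbb{R}$ with $\varepsilon_\one=0$, put $(\partial\varepsilon)_{ab}^c=\varepsilon_a+\varepsilon_b-\varepsilon_c$. We are free to replace $Y$ with $Y+\partial\varepsilon$, since this shifts the grading of $V(c;w)$ by the constant $\sum_i\varepsilon_{a_i}-\varepsilon_c$.

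\subsection{Duality versus the Hodge grading}

Composition identifies the dual space of $V_{ab}^c$ with $\Hom(a\otimes b,c)$, and the duality functor identifies the latter with $V_{b^*a^*}^{c^*}$. Let $\widetilde Y_{ab}^c\in\End(V_{ab}^c)$ be the transpose of $Y_{b^*a^*}^{c^*}$. One might expect $\widetilde Y$ to be the negative of $Y$. However, duality also reverses the orientation of the plane, and this contributes a second sign.

\begin{lemma}\label{lem:normalize}
The variations in Theorem~\ref{thm:Godfard} can be chosen so that $\widetilde Y=Y$ and $Y_{aa^*}^\one=0$ for all $a$.
\end{lemma}
\begin{proof}
Consider the anti-holomorphic involution $\iota$ of $\Mbar_3$ induced by
\[
 (z_1,z_2,z_3)\mapsto(-\bar z_3,-\bar z_2,-\bar z_1).
\]
It preserves the real chamber, exchanges the two bracketings, and acts on braids by $\sigma_i\mapsto\sigma_{3-i}^{-1}$. The dual of the braiding $c_{a,b}$ is $c_{a^*,b^*}$. Hence the duality functor gives an isomorphism of local systems
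\[
 V(e;a,b,c)\cong\iota^*\bigl(V(e^*;c^*,b^*,a^*)^\vee\bigr).
\]
The grading operator of a dual variation is minus the transpose of the original one. By \eqref{eq:Griffiths}, the pull-back of a variation along an anti-holomorphic map is a variation once its grading is negated. We thus obtain a second variation on $V(e;a,b,c)$. At the two bracketings, its grading operator is the sum of the operators $\widetilde Y$.

By Lemma~\ref{lem:VHS}(1), the difference of the two grading operators takes the same value at both bracketings. Extending $\Delta=\widetilde Y-Y$ to a natural endomorphism of the tensor product functor, we get
\[
 \Delta_{a,b}\otimes\id_c+\Delta_{a\otimes b,c}=\id_a\otimes\Delta_{b,c}+\Delta_{a,b\otimes c}.
\]
So $\Delta$ is a Davydov-Yetter $2$-cocycle. This cohomology vanishes for fusion categories \cite[Theorem 2.27]{ENO}, whence $\Delta=\partial\delta$ for some $\delta:\Irr(\cB)\to\mathbb{C}$. Since $\Delta_{ab}^c$ has real trace, we may replace $\delta$ with its real part. Theorem~\ref{thm:Godfard}(3) gives $\delta_\one=0$.

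Let $\kappa_a$ be the scalar $Y_{aa^*}^\one$. By Theorem~\ref{thm:Godfard}(1), $\kappa_{a^*}=\kappa_a$. We also have $\widetilde Y_{aa^*}^\one=\kappa_a$, so that $\delta_{a^*}=-\delta_a$. The function $\varepsilon=(\delta-\kappa)/2$ therefore satisfies
\[
 \varepsilon_a-\varepsilon_{a^*}=\delta_a,\qquad\varepsilon_a+\varepsilon_{a^*}=-\kappa_a.
\]
These two equations say that $Y+\partial\varepsilon$ has the required properties.
\end{proof}

From now on, $Y$ is normalized in this way. On $V(\one;a,b,b^*,a^*)$, let $Y_s$ and $Y_t$ be the grading operators at the bracketings
\[
 s=(a(bb^*))a^*,\qquad t=(ab)(b^*a^*).
\]

\begin{lemma}\label{lem:s-t}
We have $Y_sv_{ab}=0$ and $\varphi_{ab}Y_s=0$. Under \eqref{eq:End},
\[
 Y_t(f)=Y_{ab}\circ f+f\circ Y_{ab}\qquad(f\in\End(a\otimes b)).
\]
\end{lemma}
\begin{proof}
In the decomposition given by $s$, both $v_{ab}$ and $\varphi_{ab}$ are supported on the summand $V_{bb^*}^\one\otimes V_{a\one}^a\otimes V_{aa^*}^\one$, on which $Y_s=0$.

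For $h:c\to a\otimes b$ and $k:a\otimes b\to c$, the image of $h\circ k$ under \eqref{eq:End} is
\[
 h\otimes k^*\otimes\mathrm{coev}_c\in V_{ab}^c\otimes V_{b^*a^*}^{c^*}\otimes V_{cc^*}^\one.
\]
The three factors contribute $Y_{ab}hk$, $hk\widetilde Y_{ab}$ and $0$ to $Y_t(hk)$.
\end{proof}

\begin{lemma}\label{lem:squares}
If $Y_{aa}=0$ for all simple $a$, then all the representations $V(c;w)$ are bounded.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:s-t}, $Y_{ab}=0$ if and only if the spectrum of $Y$ on $V(\one;a,b,b^*,a^*)$ is $\{0\}$. This spectrum does not depend on the order of the letters. Comparing the words $(a,a,a^*,a^*)$ and $(a,a^*,a,a^*)$, we find that $Y_{aa^*}=0$ for all $a$.

Next, the bracketing $(aa^*)(bb^*)$ decomposes $V(\one;a,a^*,b,b^*)$ into the spaces $V_{aa^*}^x\otimes V_{bb^*}^{x^*}\otimes V_{xx^*}^\one$, on which the grading operator is zero. Reordering the letters again, we get $Y_{ab}=0$ for all $a$ and $b$. Now Theorem~\ref{thm:Godfard}(2) and Lemma~\ref{lem:VHS}(3) apply.
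\end{proof}

\subsection{Bounded link invariants}

A bounded matrix coefficient cannot see the unbounded part of a semisimple representation. More precisely:

\begin{lemma}\label{lem:coefficient}
Let $V=\bigoplus_iW_i\otimes N_i$ be a finite-dimensional semisimple representation of a group $\Gamma$, and let $v\in V$ and $\varphi\in V^\vee$. Suppose that $\varphi(xv)\ne0$ for some $x\in\mathfrak{N}(V)$. Then there are $\alpha,\gamma,\alpha'\in\Gamma$ such that
\[
 \limsup_{k\to\infty}|\varphi(\alpha\gamma^k\alpha'v)|^{1/k}>1.
\]
\end{lemma}
\begin{proof}
The image of $\mathbb{C}\Gamma$ in $\End(V)$ is $\bigoplus_i\End(W_i)$. The form $x\mapsto\varphi(xv)$ is non-zero on $\End(W_i)$ for some unbounded $W_i$. Since $\End(W_i)$ is a simple algebra, the character of $W_i$ is a finite linear combination of functions $\gamma\mapsto\varphi(\alpha\gamma\alpha'v)$ with $\alpha,\alpha'\in\Gamma$.

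This character is unbounded. Indeed, the image of $\Gamma$ contains a basis $\{\gamma_j\}$ of $\End(W_i)$, and the traces $\tr(\gamma\gamma_j)$ are linear coordinates of $\gamma$. Hence some $\gamma$ has spectral radius $r>1$ on $W_i$. Since $\limsup_k|\tr(\gamma^k\,|\,W_i)|^{1/k}=r$, the claim follows.
\end{proof}

The main result of this section is:

\begin{proposition}\label{prop:bounded}
Suppose that $d_a>0$ for all simple $a$. Let $t_{ab}\ge0$ be real numbers with $t_{aa}>0$ for all $a$. If the function
\[
 P_4\to\mathbb{C},\qquad\beta\mapsto\sum_{a,b}t_{ab}J_{ab}(\beta)
\]
is bounded, then all the representations $V(c;w)$ are bounded.
\end{proposition}
\begin{proof}
Put
\[
 V=\bigoplus_{a,b}V(\one;a,b,b^*,a^*),\qquad v=\sum_{a,b}v_{ab},\qquad\varphi=\sum_{a,b}t_{ab}\varphi_{ab}.
\]
The given function is $\varphi(\beta v)$. By Lemma~\ref{lem:VHS}(2), the operator $Z=Y_t-Y_s$ lies in $\mathfrak{N}(V)$, and so does $Z^2$. Hence $\varphi(Z^2v)=0$ by Lemma~\ref{lem:coefficient}. On the other hand, Lemma~\ref{lem:s-t} and \eqref{eq:trace} give
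\begin{equation}\label{eq:key}
 \varphi(Z^2v)=\varphi(Y_t^2v)=4\sum_{a,b,c}t_{ab}\,d_c\tr\bigl((Y_{ab}^c)^2\bigr).
\end{equation}
Each $Y_{ab}^c$ is diagonalizable with real eigenvalues, so every term on the right is non-negative. It follows that $Y_{aa}=0$ for all $a$, and Lemma~\ref{lem:squares} applies.
\end{proof}

The following variant needs no assumption on the signs of the dimensions.

\begin{proposition}\label{prop:three}
If the representation $V(a;a,a,a^*)$ of $P_3$ is bounded for every simple $a$, then all the representations $V(c;w)$ are bounded.
\end{proposition}
\begin{proof}
The group $P_4$ acts on $V=V(\one;a,a,a^*,a^*)\cong V(a;a,a,a^*)$ through the mapping class group of the sphere with four boundary components. That group is generated by the image of $P_3$ and the boundary twists, which act by roots of unity. Hence $V$ is bounded, and $Y_t=Y_s$ by Lemma~\ref{lem:VHS}(2). Applying both sides to $v_{aa}$, we get $2Y_{aa}=0$. Now use Lemma~\ref{lem:squares}.
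\end{proof}

\section{From unitary braids to $C^*$-structures}\label{sec:C-star}

Invariant inner products on the spaces $V(c;w)$ are in general far from unique, and there is no evident way to choose them compatibly with tensor products. Nevertheless, we have:

\begin{theorem}\label{thm:C-star}
Let $\cB$ be a pseudo-unitary braided fusion category. If all the representations $V(c;w)$ are bounded, then $\cB$ is unitarizable.
\end{theorem}

We first prove a positivity property of tangles, and then apply the real Nullstellensatz to the variety of associators. The second step adapts Szegedy's argument for edge coloring models \cite{Sze}; see also \cite{PS}. Invariant theory was applied to associators by Hagge and Titsworth \cite{HT}.

In \S\ref{subsec:positivity} and \S\ref{subsec:associators}, $\cB$ satisfies the hypotheses of Theorem~\ref{thm:C-star} and carries its positive spherical structure. We also assume there that its symmetric center is $\mathrm{Vec}$ or $\mathrm{sVec}$. This last assumption is removed in \S\ref{subsec:proof}.

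\subsection{Reflection positivity}\label{subsec:positivity}

For an object $w$ of $\cT$, let $r_a(w)$ be the identity tangle of $w$ encircled by a loop colored by $a$. Let $\theta(w)$ be the full twist of $w$. We define
\[
 p_w=\frac{1}{\dim(\cB)}\sum_{a}d_a\,r_a(w)\circ\frac{\id+\theta(w)}{2}\in\End_\cT(w).
\]
The normalized sum of loops evaluates to the projection onto the part of $X_w$ lying in the symmetric center \cite[Lemma 2.13]{Mue}. The non-trivial simple object of that center, if there is one, has twist $-1$. Hence both $\val{p_w}$ and $\val{p_w^\dagger}$ are equal to the projection onto the $\one$-isotypic part of $X_w$.

Let $\mathcal{A}_w\subset\End_\cT(w)$ be the algebra generated by the framed braids from $w$ to $w$ and by the conjugates of the elements $\id\otimes p_u\otimes\id$ by framed braids. The proof of the next lemma is an averaging argument of de Finetti type (cf.\ \cite{GK}).

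\begin{lemma}\label{lem:average}
$\Tr\val{x^\dagger x}\ge0$ for all $x\in\mathcal{A}_w$.
\end{lemma}
\begin{proof}
The braids from $w$ to $w$ form a group containing the pure braid group with finite index. Thus each $V(c;w)$ has an inner product invariant under all framed braids from $w$ to $w$. By \eqref{eq:trace} and $d_c>0$, the inequality holds whenever $x$ is a linear combination of such braids.

Write $\tau$ for the trace, and $E$ for the right partial trace, both normalized to preserve the identity. Consider the elements $x\in\End_\cT(w)$ for which there are a word $u$ and a linear combination $y$ of framed braids from $wu$ to $wu$ such that
\begin{equation}\label{eq:dilation}
 \val{x}=E\val{y},\qquad\val{x^\dagger}=E\val{y^\dagger}.
\end{equation}
These elements form an algebra. To represent a sum or a product, use two separate blocks of auxiliary strands, and let the second block reach $w$ by passing over the first. An encircling loop is the partial closure of a pure braid with one auxiliary strand. Hence every $x\in\mathcal{A}_w$ satisfies \eqref{eq:dilation} for some $u$ and $y$.

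On the word $wu^m$, let $y_k$ be the copy of $y$ acting on $w$ and the $k$-th block $u$, this block passing over the preceding ones. Closing the blocks from right to left, we find
\[
 \tau\val{y_k^\dagger y_l}=\tau\val{x^\dagger x}\quad(k\ne l),\qquad\tau\val{y_k^\dagger y_k}=\tau\val{y^\dagger y}.
\]
The first paragraph, applied to $y_1+\dots+y_m$, gives
\[
 m(m-1)\,\tau\val{x^\dagger x}+m\,\tau\val{y^\dagger y}\ge0.
\]
Divide by $m^2$ and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:positivity}
$\val{\xi^\dagger\xi}\ge0$ for all $\xi\in\Hom_\cT(\emptyset,w)$.
\end{lemma}
\begin{proof}
For a word $u$ which is a concatenation of pairs $(a,+)(a,-)$, let $\cup_u:\emptyset\to u$ be the tensor product of the corresponding cups. Let $d_u=\val{\cup_u^\dagger\cup_u}>0$. Let $e_u$ be the tensor product of the elements $d_a\,p_{(a,+)(a,-)}$. Then $\val{e_u}=\val{e_u^\dagger}=\val{\cup_u\cup_u^\dagger}$.

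Every tangle $\emptyset\to w$ is isotopic to $(\id_w\otimes\cup_u^\dagger)\,\beta\,\cup_{u'}$ for some $u$, $u'$ and some framed braid $\beta$. We may enlarge $u$ by adding split unknots and dividing by their values, as this changes neither $\val{\xi}$ nor $\val{\xi^\dagger}$. The pairs in $u'$ are determined by $wu$ up to order. So we may assume that
\[
 \xi=\sum_i\lambda_i(\id_w\otimes\cup_u^\dagger)\,\beta_i\,\cup_{u'}
\]
with the same $u$ and $u'$ in all terms. Put
\[
 x=\sum_i\lambda_i\,\beta_1^{-1}(\id_w\otimes e_u)\,\beta_i\,e_{u'}\in\mathcal{A}_{u'}.
\]
Then $\Tr\val{x^\dagger x}=d_ud_{u'}\val{\xi^\dagger\xi}$, and Lemma~\ref{lem:average} applies.
\end{proof}

\subsection{Associators}\label{subsec:associators}

Choose arbitrary inner products on the spaces $V_{ab}^c$, and put
\begin{gather*}
 G=\prod_{a,b,c}GL(V_{ab}^c),\qquad K=\prod_{a,b,c}U(V_{ab}^c),\\
 W=\bigoplus_{a,b,c,e,x,y}\Hom_{\mathbb{C}}(V_{ab}^x\otimes V_{xc}^e,\ V_{bc}^y\otimes V_{ay}^e).
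\end{gather*}
We identify $W^\vee$ with the space of maps in the opposite direction. The associator of $\cB$ is a point $F\in W$, with inverse $F^{-1}\in W^\vee$. For a polynomial $f$ on $W\oplus W^\vee$, we define
\[
 f^\sharp(A,B)=\overline{f(B^*,A^*)},\qquad\Phi(f)=\int_Kf\bigl(k\cdot(F,F^{-1})\bigr)\,dk,
\]
where $*$ denotes the Hilbert space adjoint and $dk$ is the normalized Haar measure. Thus $\Phi(f)$ is the value at $(F,F^{-1})$ of the $G$-invariant part of $f$. Restriction to the points $(A,A^*)$ identifies the $\sharp$-fixed polynomials with the real polynomial functions on the real vector space underlying $W$.

\begin{lemma}\label{lem:Phi}
$\Phi(f^\sharp f)\ge0$ for every polynomial $f$.
\end{lemma}
\begin{proof}
{\em Step 1.} By a {\em tensor space}, we mean a tens product of spaces $V_{ab}^c$ and their duals. We identify $V_{ab}^c$ with the $\one$-isotypic part of $a\otimes b\otimes c^*$, and its dual with that of $c\otimes b^*\otimes a^*$. The resulting pairing of $k:a\otimes b\to c$ with $h:c\to a\otimes b$ is $\Tr(kh)$. In this way, a tensor space $U$ becomes the direct summand of some $X_w$ cut out by a tensor product of projections $\val{p_u}$.

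Call linear maps $\phi:U\to U'$ and $\psi:U'\to U$ a {\em mirror pair} if, after extension by zero, they are equal to $\val{\xi}$ and $\val{\xi^\dagger}$ for some morphism $\xi$ of $\cT$. For direct sums of tensor spaces, we require this of each component. Mirror pairs are closed under composition, tensor product and exchange of the two members. They are also closed under linear combination, with conjugate coefficients on the second member.

The multiples of $\one$ form a ribbon subcategory of $\cB$ equivalent to $\mathrm{Vec}$. So, by composing crossings, caps and cups with the elements $p_u$, we obtain two kinds of mirror pairs:
\begin{enumerate}
\item[(i)] a permutation of tensor factors, together with its inverse;
\item[(ii)] the contraction of a factor with its dual, together with the insertion of the canonical element.
\end{enumerate}
In both cases, the two maps are adjoint for our inner products. By the first fundamental theorem of invariant theory, the composites of such maps span the $G$-equivariant maps between tensor spaces. Therefore $(R,R^*)$ is a mirror pair for every $G$-equivariant map $R$.

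{\em Step 2.} For $h\in V_{ab}^x$, $h'\in V_{xc}^e$, $k:b\otimes c\to y$ and $k':a\otimes y\to e$, the pairing of $k\otimes k'$ with $F(h\otimes h')$ is
\[
 d_y\Tr\bigl(k'(\id_a\otimes k)(h\otimes\id_c)h'\bigr).
\]
The trace is the value of a planar tetrahedral graph with four coupons. Pulling the coupons to the top, we present this component of $F$ as $d_y\val{\xi}$, where $\xi$ is a tangle with empty source followed by four elements $p_u$. The corresponding component of $F^{-1}$ is given in the same way by $d_x$ times the reflected graph. It is therefore equal to $d_x\val{\xi^\dagger}$.

Now act on $(F,F^{-1})$ by the element of $G$ which is the scalar $d_c^{-1/2}$ on each $V_{ab}^c$. This does not change $\Phi$, and it turns both $d_y$ and $d_x$ into $\sqrt{d_xd_y}$. So we may assume that $F:\mathbb{C}\to W$ and $F^{-1}:W\to\mathbb{C}$ form a mirror pair. Composing with (ii), we see that $F^{-1}:\mathbb{C}\to W^\vee$ and $F:W^\vee\to\mathbb{C}$ also do.

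{\em Step 3.} Let $U=\bigoplus_{m\le\deg f}(W\oplus W^\vee)^{\otimes m}$. By Step 2, the vector and the linear form
\[
 P=\sum_m(F,F^{-1})^{\otimes m}\in U,\qquad P'=\sum_m(F^{-1},F)^{\otimes m}\in U^\vee
\]
are a mirror pair. The polynomial $f$ is given by a linear form $\ell$ on $U$, and
\[
 \Phi(f^\sharp f)=P'(QP),\qquad Q=\int_Kk^{-1}\ell^*\ell\,k\,dk.
\]
The operator $Q$ is positive semidefinite and $G$-equivariant. Hence $Q=R^*R$ with $R$ equivariant. By Step 1, $RP$ and $P'R^*$ form a mirror pair. Thus $\Phi(f^\sharp f)$ is a sum of numbers $\val{\xi^\dagger\xi}$, one for each tensor space in $U$. These are non-negative by Lemma~\ref{lem:positivity}.
\end{proof}

\begin{lemma}\label{lem:orbit}
The $G$-orbit of $F$ contains a unitary associator.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:Phi}, $\Phi$ is real on $\sharp$-fixed polynomials and non-negative on their squares. In the real algebra of these polynomials, let $I$ be the ideal generated by the elements $f-f(F,F^{-1})$ with $f$ invariant under $G$. Then $\Phi(I)=0$. If $I$ had no real zero, the real Nullstellensatz would give $1+\sum_jf_j^2\in I$ for some $f_j$, although $\Phi$ is at least $1$ on this element. Hence there is $A\in W$ such that
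\begin{equation}\label{eq:invariants}
 f(A,A^*)=f(F,F^{-1})\qquad\text{for all $G$-invariant }f.
\end{equation}

Let $\mathcal{X}\subset W\oplus W^\vee$ be the variety of pairs consisting of an invertible solution of the pentagon equation and its inverse. It is the zero set of a $G$-equivariant polynomial map $q$ with values in a direct sum of tensor spaces. If $q_j$ are the coordinates of $q$ in an orthonormal basis, then $\sum_jq_j^\sharp q_j$ is invariant under $K$, and hence under $G$. It vanishes at $(F,F^{-1})$. By \eqref{eq:invariants}, $\sum_j|q_j(A,A^*)|^2=0$. So $(A,A^*)\in\mathcal{X}$, that is, $A$ is a unitary solution of the pentagon equation.

Let $\mathcal{X}_0\subset\mathcal{X}$ be the closed set of points with the same invariants as $(F,F^{-1})$. Each of its points defines a semisimple monoidal category with the fusion rules of $\cB$; recall that the existence of a unit is a property \cite[\S2.1]{EGNO}. This category is rigid provided that, for each $a$, the component
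\[
 V_{aa^*}^\one\otimes V_{\one a}^a\to V_{a^*a}^\one\otimes V_{a\one}^a
\]
of the associator is non-zero. The product of this component with the corresponding component of the inverse is an invariant. Its value on $\mathcal{X}_0$ is $d_a^{-2}\ne0$. So every point of $\mathcal{X}_0$ defines a fusion category.

By Ocneanu rigidity \cite[Theorems 2.27 and 2.28]{ENO}, the orbit of such a point is open in $\mathcal{X}$. All the orbits in $\mathcal{X}_0$ are therefore closed. Since invariants separate closed orbits, $\mathcal{X}_0$ is a single orbit.
\end{proof}

\subsection{The general case}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:C-star}]
If the symmetric center is $\mathrm{Vec}$ or $\mathrm{sVec}$, then Lemma~\ref{lem:orbit} provides inner products on the spaces $V_{ab}^c$ for which the associator is unitary. This means that $\cB$ is unitarizable.

In general, let $\Rep(\Gamma)$ be the maximal Tannakian subcategory of the symmetric center. The de-equivariantization $\cB_\Gamma$ is a pseudo-unitary braided fusion category whose symmetric center is $\mathrm{Vec}$ or $\mathrm{sVec}$. It receives a dominant braided functor from $\cB$, and $\cB\simeq(\cB_\Gamma)^\Gamma$; see \cite[\S8.23]{EGNO}.

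The functor is linear on endomorphism algebras, so it preserves the boundedness of braid group images. Boundedness is also preserved when the color of each strand is replaced with a direct summand. Thus $\cB_\Gamma$ satisfies the hypothesis of the theorem, and it is unitarizable by the first case.

By \cite{Reu}, the $2$-groupoid of unitary fusion categories is equivalent to that of unitarizable ones. So the action of $\Gamma$ on $\cB_\Gamma$ can be made unitary. The equivariantization of a unitary action of a finite group is unitarizable.
\end{proof}

\section{Criteria for unitarizability}\label{sec:criteria}

\subsection{Braided categories}

We can now answer Problem~\ref{prob:2}.

\begin{theorem}\label{thm:braided}
Let $\cB$ be a pseudo-unitary braided fusion category with its positive spherical structure. The following are equivalent:
\begin{enumerate}
\item $\cB$ is unitarizable.
\item $|J_{aa}(\beta)|\le d_a^2$ for all simple $a$ and all $\beta\in P_4$.
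\item The function $J_{aa}$ is bounded on $P_4$ for all simple $a$.
\item The representation $V(a;a,a,a^*)$ of $P_3$ is bounded for all simple $a$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that (1) holds. The braiding is then unitary \cite{Gal}, which gives (4). We can choose duals so that $\varphi_{aa}$ is the adjoint of $v_{aa}$, and then $\|v_{aa}\|^2=d_a^2$. The Cauchy-Schwarz inequality gives (2), and (2) implies (3).

Conversely, each of (3) and (4) implies that all the representations $V(c;w)$ are bounded. For (3), this is Proposition~\ref{prop:bounded} with $t_{ab}=\delta_{ab}$. For (4), it is Proposition~\ref{prop:three}. Theorem~\ref{thm:C-star} then gives (1).
\end{proof}

For modular categories, pseudo-unitarity need not be assumed.

\begin{theorem}\label{thm:modular}
A modular category $\cB$ is unitarizable if and only if \eqref{eq:link-bound} holds for all simple $a$ and all two-bridge links $L$ with two components.
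\end{theorem}
\begin{proof}
Neither side of \eqref{eq:link-bound} depends on the framing or, by Lemma~\ref{lem:sign}, on the spherical structure. The necessity follows from the Cauchy-Schwarz inequality as above. For the converse, apply \eqref{eq:link-bound} to the Hopf link colored by the object $o$ of Lemma~\ref{lem:o}. This gives $|d_o|\FPdim(o)\le d_o^2$, so $|d_o|\ge1$ and $\cB$ is pseudo-unitary. Now Theorem~\ref{thm:braided} applies.
\end{proof}

\subsection{Spherical fusion categories}\label{subsec:spherical}

We use the following result of \cite{CGGH,GYZ}: a separable algebra in a unitary fusion category is isomorphic to a $Q$-system. Consequently, its categories of modules and of bimodules are unitarizable.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
$(1)\Rightarrow(2)$. Since $\TV_\cC$ does not depend on the spherical structure, we may use the positive one. Then $\cZ(\cC)$ is a unitary modular category, and (2) is the known bound recalled in the introduction.

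$(2)\Rightarrow(3)$. Only pseudo-unitarity needs a proof. Let $\Sigma_h$ be the closed surface of genus $h$. We have $g(\Sigma_h\times S^1)\le2h+1$. With $D=\dim(\cC)$, the Verlinde formula and (2) give
\[
 \sum_{a\in\Irr(\cZ(\cC))}(D/d_a)^{2h-2}=\TV_\cC(\Sigma_h\times S^1)\le D^{2h}.
\]
All the terms on the left are positive. Letting $h\to\infty$, we find that $|d_a|\ge1$ for all $a$. By Lemma~\ref{lem:o}, $\cZ(\cC)$ is pseudo-unitary, and hence so is $\cC$.

$(3)\Rightarrow(1)$. We use the positive spherical structure. By \eqref{eq:M-beta}, the center $\cZ(\cC)$ satisfies the hypothesis of Proposition~\ref{prop:bounded} with $t_{ab}=d_ad_b$. So it is unitarizable by Theorem~\ref{thm:C-star}. Up to reversing the tensor product, $\cC$ is the category of modules over a connected commutative separable algebra $A$ in $\cZ(\cC)$ \cite[Lemma 3.5]{DMNO}. The braiding embeds this category as a full tensor subcategory of the category of $A$-bimodules, which is unitarizable.
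\end{proof}

\begin{remark}\label{rem:growth}
Suppose that $\cC$ is pseudo-unitary but not unitarizable. The proof shows that the right-hand side of \eqref{eq:key} is then positive for $\cZ(\cC)$ and $t_{ab}=d_ad_b$. By Lemma~\ref{lem:coefficient}, there are $\alpha,\gamma,\alpha'\in P_4$ such that
\[
 \limsup_{k\to\infty}\bigl|\TV_\cC(M_{\alpha\gamma^k\alpha'})\bigr|^{1/k}>1.
\]
Thus, for a pseudo-unitary category, the invariants of genus two either are at most $\dim(\cC)$ in absolute value, or grow exponentially along such a sequence.
\end{remark}

\subsection{Example I. Semisimple Hopf algebras}

\begin{corollary}\label{cor:Hopf}
For a finite-dimensional semisimple Hopf algebra $H$, the following are equivalent:
\begin{enumerate}
\item $H$ has an involution making it into a Hopf $C^*$-algebra.
\item $|K_H(M)|\le\dim(H)^{g(M)}$ for every $3$-manifold $M$.
\item $K_H$ is bounded on the $3$-manifolds of Heegaard genus at most two.
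\end{enumerate}
\end{corollary}
\begin{proof}
The category $\Rep(H)$ is pseudo-unitary of dimension $\dim(H)$. By Theorem~\ref{thm:main}, each of (2) and (3) is equivalent to its unitarizability, which follows from (1). Conversely, give $\Rep(H)$ a $C^*$-structure. The module category defined by the forgetful functor is unitarizable \cite{CGGH}, so this functor is isomorphic to a unitary fiber functor. Tannaka-Krein reconstruction now gives (1).
\end{proof}

When these conditions hold, Shimizu's theorem \cite[\S5]{Shi} applies to $H$. The indicator of a simple $H$-module then tells whether it is real, complex or quaternionic for the real form $\{h\in H\mid S(h)^*=h\}$.

\subsection{Example II. Symmetric and exterior squares}

We give one situation in which the estimate for two-bridge links can be proved directly. On $V_{aa}^c$, the braiding $c_{a,a}$ has at most two eigenvalues, namely the square roots of $\theta_c\theta_a^{-2}$. Its eigenspaces play the role of the multiplicity spaces of $c$ in the symmetric and exterior squares of $a$.

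\begin{corollary}
Let $\cB$ be a pseudo-unitary braided fusion category. If all these eigenspaces have dimension at most one, then $\cB$ is unitarizable.
\end{corollary}
\begin{proof}
We embed $\cB$ in the modular category $\cZ(\cB)$ and allow colors from $\cZ(\cB)$. First we claim that
\begin{equation}\label{eq:mirror}
 \val{L^\dagger}=\overline{\val{L}}
\end{equation}
for every link $L$. Write $L$ as the closure of a framed braid $\beta:w\to w$. By Theorem~\ref{thm:Godfard}(1), we can average a polarization of $V(c;w)$ over the permutations preserving $w$. This gives a non-degenerate Hermitian form invariant under $\beta$. So the traces of $\beta$ and $\beta^{-1}$ on $V(c;w)$ are complex conjugate, and \eqref{eq:mirror} follows from \eqref{eq:trace}.

Fix a simple object $a$ of $\cB$. By hypothesis, the commutant of $c_{a,a}$ in $\End(a\otimes a)$ is spanned by the projections $e_i$ onto the eigenspaces. Since the $S$-matrix is invertible, each isotypic projection is a linear combination of encircling loops. Hence $e_i=\val{\epsilon_i}$, where $\epsilon_i$ is a polynomial in such loops and the crossing. Applying $\dagger$ conjugates the eigenvalues of the loops and of the crossing, so $\val{\epsilon_i^\dagger}=e_i$ as well.

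For $\beta\in P_4$, let $T$ be the tangle corresponding to $\beta v_{aa}$ under \eqref{eq:End}. It is a rational tangle. Up to an exchange of the framings of its two strands, it is therefore invariant under the half-turn about the vertical axis \cite{KL}. This means that $\val{T}$ commutes with $c_{a,a}$, so $\val{T}=\sum_i\lambda_ie_i$. By \eqref{eq:mirror}, $\Tr(\val{T^\dagger}e_i)=\bar\lambda_i\Tr(e_i)$. The closure of $T^\dagger T$ is the trivial link, whence
\[
 \sum_i|\lambda_i|^2\Tr(e_i)=d_a^2=\sum_i\Tr(e_i).
\]
As $\Tr(e_i)>0$, we get $|J_{aa}(\beta)|=|\sum_i\lambda_i\Tr(e_i)|\le d_a^2$. Theorem~\ref{thm:braided} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} N. Andruskiewitsch, {\em About finite dimensional Hopf algebras}, Contemp. Math. 294 (2002), 1--57.

\bibitem{ABCPT} J. Asher, J. Berean-Dutcher, C. Cordova, J. Parra-Martinez and R. Tuddenham, {\em Property F implies weak integrality for non-degenerate pivotal braided fusion categories}, arXiv:2611.12836.

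\bibitem{BW} J. W. Barrett and B. W. Westbury, {\em The equality of $3$-manifold invariants}, Math. Proc. Cambridge Philos. Soc. 118 (1995), 503--510.

\bibitem{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, {\em Haploid algebras in $C^*$-tensor categories and the Schellekens list}, arXiv:2211.12790.

\bibitem{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, {\em The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013), 135--177.

\bibitem{Del} P. Deligne, {\em Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, {\em Tensor categories}, Amer. Math. Soc., 2015.

\bibitem{ENO} P. Etingof, D. Nikshych and V. Ostrik, {\em On fusion categories}, Ann. of Math. 162 (2005), 581--642.

\bibitem{Gal} C. Galindo, {\em On braided and ribbon unitary fusion categories}, Canad. Math. Bull. 57 (2014), 506--510.

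\bibitem{GHR} C. Galindo, S.-M. Hong and E. C. Rowell, {\em Generalized and quasi-localizations of braid group representations}, arXiv:1105.5048.

\bibitem{Gar} S. Garoufalidis, {\em Applications of TQFT invariants in low dimensional topology}, Topology 37 (1998), 219--224.

\bibitem{God1} P. Godfard, {\em Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem{God2} P. Godfard, {\em Semisimplicity of conformal blocks}, arXiv:2507.06318.

\bibitem{GK} R. Gohm and C. K\"ostler, {\em Noncommutative independence from the braid group $B_\infty$}, Comm. Math. Phys. 289 (2009), 435--482.

\bibitem{GYZ} L. Giorgetti, W. Yuan and X. Zhao, {\em Separable algebras in multitensor $C^*$-categories are unitarizable}, arXiv:2312.12019.

\bibitem{HT} T. Hagge and M. Titsworth, {\em Geometric invariants for fusion categories}, preprint, 2015.

\bibitem{JR} T. Johnson-Freyd and D. Reutter, {\em Minimal nondegenerate extensions}, arXiv:2105.15167.

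\bibitem{Kap} S. J. Kaplan, {\em Constructing framed $4$-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. 254 (1979), 237--263.

\bibitem{KL} L. H. Kauffman and S. Lambropoulou, {\em On the classification of rational tangles}, Adv. in Appl. Math. 33 (2004), 199--237.

\bibitem{Kup} G. Kuperberg, {\em Involutory Hopf algebras and $3$-manifold invariants}, Internat. J. Math. 2 (1991), 41--66.

\bibitem{LR} E. Li and Y. Ruan, {\em Property F and weak integrality of braided fusion categories}, arXiv:2611.06505.

\bibitem{Mue} M. M\"uger, {\em On the structure of modular categories}, Proc. London Math. Soc. 87 (2003), 291--308.

\bibitem{NS} S.-H. Ng and P. Schauenburg, {\em Congruence subgroups and generalized Frobenius-Schur indicators}, Comm. Math. Phys. 300 (2010), 1--46.

\bibitem{PS} C. Procesi and G. Schwarz, {\em Inequalities defining orbit spaces}, Invent. Math. 81 (1985), 539--554.

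\bibitem{Reu} D. Reutter, {\em Uniqueness of unitary structure for unitarizable fusion categories}, arXiv:1906.09710.

\bibitem{Shi} K. Shimizu, {\em Frobenius-Schur theorem for $C^*$-categories}, arXiv preprint, 2012.

\bibitem{Sim} C. T. Simpson, {\em Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 75 (1992), 5--95.

\bibitem{Sze} B. Szegedy, {\em Edge coloring models and reflection positivity}, J. Amer. Math. Soc. 20 (2007), 969--988.

\bibitem{Tur} V. Turaev, {\em Quantum invariants of knots and $3$-manifolds}, de Gruyter, 1994.

\bibitem{TV} V. Turaev and A. Virelizier, {\em Monoidal categories and topological field theory}, Progr. Math. 322, Birkh\"auser, 2017.

\end{thebibliography}
\end{document}
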